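\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,cite}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PV}{\mathop{\rm PV}\nolimits}
\newcommand{\dv}{\mathop{\rm div}\nolimits}
\newcommand{\sfm}{\mathsf{m}}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\title[Lipschitz solutions to the Muskat problem]{Uniqueness, regularity, and global existence of Lipschitz solutions to the Muskat problem\\ with large viscosity contrast}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the two-phase Muskat problem without surface tension in any dimension. We work in the critical class of Lipschitz interfaces that have bounded velocity and satisfy the Rayleigh-Taylor condition uniformly. The slope may be arbitrarily large and need not be continuous. If the ratio of the viscosities is small in terms of these scale invariant bounds, we prove that weak solutions in this class are unique, that they are smooth at positive times, and that each initial state in the class generates a global solution.
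\end{abstract}

\maketitle

\section{Introduction}\label{Sec:1}

This paper concerns the free boundary problem
\begin{equation}\label{P}
\begin{aligned}
v_\pm=-\frac{\mathsf k}{\mu_\pm}\nabla(p_\pm+\rho_\pm \mathsf g y),\qquad \dv v_\pm&=0&&\text{for } \pm(y-f-Vt)>0,\\
p_+=p_-,\qquad v_\pm\cdot(-\nabla f,1)&=\partial_tf+V&&\text{for } y=f+Vt,
\end{aligned}
\end{equation}
with $v_\pm\to Ve$ at infinity and $f(0,\cdot)=f_0$. Here $X=(x,y)\in\R^d\times\R$, $d\geq1$, and $e=(0,1)$. The system models two fluids with viscosities $\mu_\pm>0$ and densities $\rho_\pm$ in a porous medium of permeability $\mathsf k$. The constant $\mathsf g$ is gravity, $V$ is the vertical speed of the far field, and the unknown $f=f(t,x)$ describes the interface. As in \cite{AM} we set
\[
\Theta:=\mathsf g(\rho_--\rho_+)+\frac{\mu_--\mu_+}{\mathsf k}V,\qquad a_\mu:=\frac{\mu_--\mu_+}{\mu_-+\mu_+},\qquad C_\Theta:=\frac{\mathsf k\Theta}{\mu_-+\mu_+},
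\]
and we assume $\Theta>0$. The Rayleigh-Taylor condition reads $C_\Theta+a_\mu\partial_tf>0$.

\subsection*{The critical class for \eqref{P}}
The problem is invariant under $f\mapsto\lambda^{-1}f(\lambda t,\lambda x)$. For $d=1$, Abels and Matioc \cite{AM} proved local well-posedness in $W^s_p(\R)$ for $1<p<\infty$ and $1+1/p<s<2$. In these spaces the slope, the velocity, and the Rayleigh-Taylor function are H\"older continuous. We go to the critical endpoint $s=1$, $p=\infty$, where these three quantities are only bounded.

\subsection*{Reformulation of \eqref{P}}
Let $\mu_->\mu_+$; the opposite case is obtained by reflection. Put
\[
\mu:=\mu_+/\mu_-,\qquad \kappa:=1-\mu,\qquad U:=C_\Theta/a_\mu.
\]
We use $y+(U-V)t$ as the vertical variable, $Ut$ as time, and $u:=e+(v-Ve)/U$ as the velocity. This classical change of frame removes gravity. With $F:=f+t$ and $\chi:={\bf 1}_{[y<F]}$, the problem becomes
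\begin{equation}\label{P'}
(\mu+\kappa\chi)u=-\nabla q,\qquad \dv u=0,\qquad \partial_t\chi+\dv(\chi u)=0\qquad\text{in }\R^{d+1},
\end{equation}
with $u\to e$ at infinity. The Rayleigh-Taylor condition is now $\partial_tF>0$: the more viscous fluid advances.

A \emph{state} is a pair $(F,q)$ of Lipschitz functions such that $F$ differs from a constant by an element of $L_2(\R^d)$, the first two equations in \eqref{P'} hold in distributions, and $u-e\in L_2(\R^{d+1})$. By the Lax-Milgram lemma, $F$ determines $u$, and $u$ exists whenever $f\in H^{1/2}(\R^d)$. Thus the essential restriction is that $u$ be bounded. We write
\[
\Omega_\pm:=[\pm(y-F)>0],\qquad\Gamma:=[y=F],\qquad\nu:=(-\nabla F,1),\qquad\omega:=u\cdot\nu|_\Gamma .
\]
Given $M\geq1$ and $\eta>0$, the state is \emph{$(M,\eta)$-admissible} if
\begin{equation}\label{ADM}
|\nabla F|\leq M,\qquad M^{-1}\leq\omega\leq M,\qquad \mu|u|=|\nabla q|\leq\eta\quad\text{in }\Omega_+.
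\end{equation}
These conditions are scale invariant. For given bounds on the slope, the velocity, and $1/\omega$, they hold with a fixed $M$ and $\eta=O(\mu)$.

A \emph{solution} on $[0,T]$ is a distributional solution to \eqref{P'} such that $F$ is Lipschitz in $(t,x)$, $\nabla q$ is bounded, $f\in L_\infty(0,T;L_2)$, and $u-e\in L_2((0,T)\times\R^{d+1})$. For almost every $t$ the pair $(F(t),q(t))$ is then a state with $\omega=\partial_tF$. The solution is called $(M,\eta)$-admissible if almost all of these states are.

\subsection*{Summary of known results}
For unequal viscosities, local well-posedness under the Rayleigh-Taylor condition was obtained in \cite{CCG,M18}, and in all subcritical Sobolev spaces in \cite{NP,AM,MP}. Abels, Matioc, and Walker \cite{AMW} recently reached the critical space $B^{1+1/p}_{p,1}(\R)$, which consists of ${\rm C}^1$-functions. Global solutions are known under size restrictions on the data: see \cite{SCH}, and \cite{GGPS,Ng} for the critical Wiener space and for $\dot B^1_{\infty,1}$.

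More is known for equal viscosities, including well-posedness in $H^{3/2}$ and in ${\rm C}^1$, cf. \cite{AN,CNX}. Constantin, Gancedo, Shvydkoy, and Vicol \cite{CGSV} proved uniqueness and regularity for solutions whose slope is bounded and has a uniform modulus of continuity. Global solutions exist for slopes less than one \cite{Cam} and, in a weak sense, for monotone data \cite{DLL}, while steep graphs can overturn \cite{CCFGL}. To our knowledge, no uniqueness or regularity theorem has been published for two fluids and Lipschitz solutions whose slope has large oscillations of both signs at arbitrarily small scales.

The one-phase problem $\mu=0$ has a comparison principle, and it is globally well-posed for Lipschitz data in the viscosity sense \cite{DGN,STT}. Baiocchi's transformation turns it into an obstacle problem \cite{Ba,EJ}, which Alazard and Koch \cite{AK} used to study regularization and waiting times. Regularity for small Lipschitz constants was proved in \cite{CJK}, see also \cite{Zh}. For $\mu>0$ neither the comparison principle nor the variational inequality is available.

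\subsection*{Main results and strategy of proof}
The starting point is an identity that survives for $\mu>0$. Taking the divergence in \eqref{P'} gives $\Delta q=\kappa\partial_t\chi$, hence
\begin{equation}\label{BAI}
\Delta\int_s^tq\,d\tau=\kappa\big(\chi(t)-\chi(s)\big).
\end{equation}
In the plane this is related to the evolution of the Schwarz function, cf. \cite{Ho}. For $\mu=0$ it expresses Richardson's conservation law \cite{Ri}.

A \emph{Newtonian potential} of $\Omega_-$ is a solution to $\Delta N=\chi$ with $\nabla^2N\in{\rm BMO}$. It is unique up to harmonic polynomials of degree at most two. By \eqref{BAI}, the potential in $\Omega_+$ is driven only by the pressure of the less viscous fluid. Our first result says that this side of the potential controls the interface, whatever its slope. We write $\varrho:=|y-F(x)|$, and $[\cdot]_\alpha$ denotes the H\"older seminorm.

\begin{thm}\label{T:A}
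Let $k\geq1$ and $M\geq 1$. There is $C=C(d,k,M)$ such that
\[
[\nabla^kF]_{1/2}\leq C\sup_{\Omega_+}\varrho^{1/2}|\nabla^{k+2}N|
\]
for each smooth $F$ with $|\nabla F|\leq M$ and bounded higher derivatives.
\end{thm}

Related one-sided characterizations of boundary regularity appear in \cite{KN,To,MMV}. We prove Theorem~\ref{T:A} by a blow-up argument in the manner of Simon \cite{Si}.

A point of $\Omega_+(t)$ was at distance at least $c(t-s)$ from the interface at time $s<t$. Integration in time therefore gains a full derivative there. Together with Theorem~\ref{T:A} this gives a scale invariant smoothing estimate. The identity \eqref{BAI} also yields a maximum principle for $\nabla F$ and $\partial_tF$ whose error is $O(\eta)$ for all times. For uniqueness we use a weighted Dirichlet energy of the difference of two potentials, which is dissipated because $\Omega_+$ shrinks. That argument requires no regularity beyond \eqref{ADM}.

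Our main result reads as follows.

\begin{thm}\label{MT}
Let $d\geq1$ and $M\geq1$. There exist positive constants $\eta_0,\eta_1,C_0$, depending only on $d$ and $M$, with $C_0\eta_0\leq\eta_1\leq1$ and the following properties.
\begin{itemize}
\item[(i)] {\em (Uniqueness)} Two $(2M,\eta_1)$-admissible solutions on $[0,T]$ with the same initial interface coincide.
\item[(ii)] {\em (Parabolic smoothing)} Each $(2M,\eta_1)$-admissible solution satisfies
\[
f\in{\rm C}^\infty((0,T]\times\R^d)\qquad\text{and}\qquad\|\nabla^2f(t)\|_\infty\leq C_0/t.
\]
If $d=1$, then $f$ is real-analytic for $t>0$.
\item[(iii)] {\em (Global well-posedness)} Let $\eta\leq\eta_0$, and let $f_0\in L_2(\R^d)\cap W^1_\infty(\R^d)$ define an $(M,\eta)$-admissible state. Then there is an $(M+C_0\eta,C_0\eta)$-admissible solution on $[0,\infty)$ with $f(0)=f_0$. On $L_2$-bounded sets of such data, the map $f_0\mapsto f$ is continuous for locally uniform convergence.
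\end{itemize}
\end{thm}

The proof is completed at the end of Section~\ref{Sec:5}.

\begin{rem}
\begin{itemize}
\item[(a)] The size of the interface is not restricted. By Lemma~\ref{L:COMP}, applied with a flat reference state, each $\varphi\in{\rm C}_0^\infty(\R^d)$ is $(C,C\mu)$-admissible for small $\mu$, with $C=C(\varphi)$. Neither a modulus of continuity of $\nabla f_0$ nor a summability condition over scales enters the theorem.
\item[(b)] The case $\Theta<0$ is the time reversal of the case $\Theta>0$. By (ii), a solution whose reversal is $(2M,\eta_1)$-admissible can only start from a ${\rm C}^\infty$ interface.
\item[(c)] We do not decide whether a bounded slope implies regularity for comparable viscosities. Data with unbounded velocity, such as typical corners, are not covered. The constants in (ii) and (iii) come from compactness arguments and are not explicit.
\end{itemize}
\end{rem}

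\subsection*{Organization of the paper}
Section~\ref{Sec:2} collects elliptic estimates. In Section~\ref{Sec:3} we prove Theorem~\ref{T:A} and compare the flows of two nearby interfaces. Section~\ref{Sec:4} treats uniqueness. In Section~\ref{Sec:5} we derive the a priori estimates and prove Theorem~\ref{MT}. Two auxiliary lemmas are proved in Appendix~\ref{Sec:A}.

\section{Preliminaries}\label{Sec:2}

We fix the notation and then record estimates for harmonic functions and for states. All of them are uniform for small $\mu$.

\subsection*{Notation}
Unless stated otherwise, constants depend only on $d$ and on the parameters $M$, $k$, $K$, $A$ of the statement at hand. They do not depend on $\mu$ or $\eta$. Whenever $(M,\eta)$-admissibility is assumed, we take $\eta\leq1/(4M^3)$.

We let $\sfm$ be the measure on $\Gamma$ given by $\int\phi\,d\sfm=\int\phi(x,F(x))\,dx$. Then $\nabla\chi=-\nu\sfm$, and every state satisfies
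\begin{equation}\label{LAP}
\Delta q=\kappa\omega\sfm.
\end{equation}
To \emph{rescale} means to pass to $\lambda^{-1}F(\lambda t,\lambda x)$ and $\lambda^{-1}q(\lambda t,\lambda X)$. A state is \emph{smooth} if $F$ differs from a constant by an element of $\bigcap_sH^s(\R^d)$. In that case all derivatives of $u$ are bounded in $\Omega_+$ and in $\Omega_-$. A solution is \emph{smooth} on a time interval $J$ if $f\in{\rm C}^1(J,H^s(\R^d))$ for all $s$.

\subsection*{Harmonic functions in graph domains}
Let $|\nabla F|\leq M$. Then $\varrho$ is comparable to the distance from $\Gamma$. For $\alpha\in(0,1)$, $j\geq1$, and $h$ harmonic in $\Omega=\Omega_\pm$ we have the classical inequalities
\begin{equation}\label{HL}
[h]_{\alpha,\Omega}\leq C\sup_\Omega\varrho^{1-\alpha}|\nabla h|,\qquad|\nabla^jh|\leq C[h]_{\alpha,\Omega}\,\varrho^{\alpha-j}.
\end{equation}

\begin{lemma}\label{L:H}
There exist $\beta=\beta(d,M)\in(0,1)$ and $C$ such that the following holds whenever $|\nabla F|\leq M$.
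\begin{itemize}
\item[(i)] If $h\in{\rm C}(\overline{\Omega_-})$ is superharmonic, $h\geq0$ on $\Gamma$, and $h\geq-O((1+|X|)^\beta)$, then $h\geq0$.
\item[(ii)] A function $\phi$ on $\Gamma$ with $[\phi]_\beta<\infty$ has a unique harmonic extension $h$ to $\Omega_-$ of growth $O((1+|X|)^\beta)$, and $[h]_{\beta,\Omega_-}\leq C[\phi]_\beta$.
\item[(iii)] Let $F$ be smooth, and let $h\in{\rm C}^1(\overline{\Omega_+})$ be harmonic with $[h]_{\beta,\Omega_+}<\infty$. Let $g$ be a bounded divergence free field in $\Omega_-$, continuous up to $\Gamma$ near $\Gamma$. If $\partial_\nu h=g\cdot\nu$ on $\Gamma$, then
\[
[h]_{\beta,\Omega_+}\leq C\|\varrho^{1-\beta}g\|_{L_\infty(\Omega_-)}.
\]
\end{itemize}
\end{lemma}

The proof is given in Appendix~\ref{Sec:A}.

\subsection*{Estimates for states}

\begin{lemma}\label{L:B}
An $(M,\eta)$-admissible state satisfies $\mu\leq\eta$ and
\[
|\nabla q|\leq2M,\qquad-\partial_yq\geq(4M^3)^{-1}\qquad\text{in }\Omega_-.
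\]
\end{lemma}
\begin{proof}
The field $u-e$ is harmonic and square integrable in $\Omega_+$, so $u\to e$ as $y\to\infty$. Hence $\mu\leq\eta$. Bounded harmonic functions in $\Omega_\pm$ have nontangential limits almost everywhere and are the Poisson integrals of these limits \cite{Da}. Since $q$ is continuous, the two limits of $\nabla q$ have the same tangential part, which is bounded by $\eta$. The normal part of $-\nabla q|_{\Omega_-}$ is $\omega\nu/|\nu|^2$. It has length at most $M$ and vertical component at least $1/(2M^3)$. The claim follows.
\end{proof}

\begin{lemma}\label{L:S}
Given $k\geq1$ and $A>0$, there are $\mu_*>0$ and $C$ with the following property. Let $\mu\leq\mu_*$, and let $(F,q)$ be a smooth state with $\|\nabla F\|_{{\rm C}^{k-1/2}}\leq A$. Assume that the oscillation of $q$ on $\Omega_\pm\cap B$ is at most $a_\pm$ for all unit balls $B$. Then $Q_\pm:=\|\nabla q\|_{{\rm C}^{k-1/2}(\Omega_\pm)}$ satisfy
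\[
Q_-\leq C(a_++a_-),\qquad Q_+\leq C(a_++\mu a_-).
\]
\end{lemma}
\begin{proof}
On $\Gamma$ we have $q_-=q_+$ and $\partial_\nu q_+=\mu\,\partial_\nu q_-$. The local Schauder estimates for the Dirichlet and Neumann problems \cite{GT,Li} give $Q_-\leq C(a_-+Q_+)$ and $Q_+\leq C(a_++\mu Q_-)$. Both norms are finite, so we can absorb when $\mu$ is small.
\end{proof}

\section{On the potential and the flow of a Lipschitz graph}\label{Sec:3}

Both results of this section concern a fixed time. By Calder\'on-Zygmund theory, $\|\nabla^2N\|_{\rm BMO}\leq C(d)$. Since $\nabla^2N$ is harmonic away from $\Gamma$, this implies
\begin{equation}\label{DN}
|\nabla^iN|\leq C\varrho^{2-i},\qquad i\geq3.
\end{equation}
The gradient $\nabla N$ is continuous. Hence, if $\nabla^2N$ is continuous up to $\Gamma$ from both sides, then
\begin{equation}\label{JUMP}
\nabla^2N|_{\Omega_-}-\nabla^2N|_{\Omega_+}=\frac{\nu\otimes\nu}{|\nu|^2}\qquad\text{on }\Gamma.
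\end{equation}

\begin{proof}[Proof of Theorem \ref{T:A}]
Both sides of the inequality scale in the same way. If it is false, there are $F_j$ with $|\nabla F_j|\leq M$ and $[\nabla^kF_j]_{1/2}=1$ whose potentials satisfy
\[
S_j:=\sup_{\Omega_+^j}\varrho^{1/2}|\nabla^{k+2}N_j|\to0.
\]
By interpolation, $\nabla F_j$ is bounded in ${\rm C}^{k-1/2}$. After a translation we have $F_j(0)=0$ and
\begin{equation}\label{CON}
|\nabla^kF_j(x_j)-\nabla^kF_j(0)|\geq\tfrac12|x_j|^{1/2}\qquad\text{for some $x_j$ with }0<|x_j|\leq C.
\end{equation}
Along a subsequence, $F_j\to F$ in ${\rm C}^k_{\rm loc}$, where $\nabla F\in{\rm C}^{k-1/2}$.\medskip

\noindent{\em Step 1: The limit.} By \eqref{HL}, $[\nabla^{k+1}N_j]_{1/2,\Omega_+^j}\to0$. For $3\leq i\leq k+1$ and $X\in\Omega_+^j$, Taylor's formula at $X+Re$ and \eqref{DN} give
\[
|\nabla^iN_j(X)|\leq C(R^{2-i}+S_jR^{k+3/2-i}),\qquad R>0.
\]
So these derivatives tend to zero uniformly in $\Omega_+^j$. We subtract from $N_j$ the second order Taylor polynomial of $N_j|_{\Omega_+^j}$ at $0$, which is harmonic. Then
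\begin{equation}\label{UP}
\|N_j\|_{{\rm C}^{k+3/2}(\Omega_+^j\cap B_R)}\to0\qquad\text{for every }R.
\end{equation}
The BMO bound and \eqref{UP} show that $N_j$ is bounded in $W^2_{p,\rm loc}$ for all $p<\infty$. Along a subsequence $N_j\to w$ in ${\rm C}^1_{\rm loc}$, where
\[
\Delta w={\bf 1}_{\Omega_-},\qquad w=0\ \text{in }\Omega_+,\qquad\nabla^2w\in{\rm BMO}.
\]

\noindent{\em Step 2: The limit is flat.} This is a special case of the theory of global solutions in \cite{CKS}; we give a direct proof. A ball of radius $R$ centered on $\Gamma$ has a fixed fraction of its volume in $\Omega_+$. By the John-Nirenberg and Morrey inequalities, $|\nabla w|\leq CR$ in this ball. Thus $|\nabla w|\leq C\varrho$, and $\nabla^2w$ is bounded in $\Omega_-$.

The field $\nabla w$ is harmonic in $\Omega_-$ and vanishes on the ${\rm C}^{3/2}$-boundary $\Gamma$. Hence $\nabla^2w$ is continuous up to $\Gamma$, where it equals $\nu\otimes\nu/|\nu|^2$. Lemma~\ref{L:H}~(i) yields
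\[
\nabla^2w\geq0,\qquad\partial_y^2w\geq(1+M^2)^{-1}\qquad\text{in }\Omega_-.
\]
Therefore $w$ is convex, and $v:=-\partial_yw$ satisfies $v\geq c\varrho$ in $\Omega_-$. It follows that $\overline{\Omega_+}=[\nabla w=0]$ is convex.

Let $X_0\in\Gamma$ have normal $\nu_0$. By convexity, $v$ is positive and harmonic in the half-space $[(X-X_0)\cdot\nu_0<0]$. The Herglotz representation gives $\lambda\geq0$ such that
\[
\lim_{R\to\infty}v(RX)/R=-\lambda X\cdot\nu_0\qquad\text{whenever }X\cdot\nu_0<0.
\]
Taking $X=-e$ shows that $\lambda>0$. For $X$ near $-e$ the left side does not depend on $X_0$. Hence $\nu_0$ is constant and $F$ is linear.\medskip

\noindent{\em Step 3: Strong convergence.} For $1\leq i\leq d$ let $\tau:=(e_i,\partial_iF)$, a constant vector. The bounded harmonic field $\nabla\partial_\tau w$ vanishes on $\Gamma$, so $\partial_\tau w=0$. Thus $\partial_\tau N_j\to0$ locally uniformly. These functions are harmonic in $\Omega_-^j$, and by \eqref{UP} their boundary values tend to zero in ${\rm C}^{k+1/2}_{\rm loc}$. Schauder estimates give
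\[
\|\partial_\tau N_j\|_{{\rm C}^{k+1/2}(\Omega_-^j\cap B_R)}\to0\qquad\text{for every }R.
\]
By \eqref{JUMP}, the jump of $\partial_y\partial_\tau N_j$ across $\Gamma_j$ is $\partial_i(F-F_j)/|\nu_j|^2$. Hence $\nabla F_j$ converges in ${\rm C}^{k-1/2}_{\rm loc}$ to the constant $\nabla F$. This contradicts \eqref{CON}.
\end{proof}

The next lemma transfers admissibility from a possibly rough state to a regular interface at bounded distance from it.

\begin{lemma}\label{L:COMP}
Given $M,K\geq1$, there are $\eta_*>0$ and $C$ with the following property. Let $(F^0,q^0)$ be an $(M,\eta)$-admissible state with $\eta\leq\eta_*$. Let $(F,q)$ be a smooth state with
\[
|\nabla F|\leq M,\qquad[\nabla F]_{1/2}\leq K,\qquad K^{-1}\leq F-F^0\leq K.
\]
Then $(F,q)$ is $(C,C\eta)$-admissible. Moreover, with $\Omega_\pm$ denoting the domains of $F$,
\begin{equation}\label{COMP}
[q-q^0]_{\beta,\Omega_+}+\|\nabla q\|_{{\rm C}^{1/2}(\Omega_+)}\leq C\eta,\qquad[q-q^0]_{\beta,\Omega_-}\leq C.
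\end{equation}
\end{lemma}
\begin{proof}
{\em Step 1.} The function $h:=q-q^0$ is Lipschitz. Outside a horizontal slab, $\nabla h$ is harmonic and square integrable, so it is $O(1/|y|)$. Hence $B:=[h]_{\beta,\Omega_+}$ and $[h]_{\beta,\Omega_-}$ are finite.

Let $q^1:=q^0(\cdot-2Ke)$ and $\widetilde h:=q-q^1$. Then $\widetilde h$ is harmonic in $\Omega_-$. By Lemma~\ref{L:B}, the function $\widetilde h-h=q^0-q^1$ and its gradient are bounded by $C$. Lemma~\ref{L:H}~(ii) gives
\begin{equation}\label{TH}
[\widetilde h]_{\beta,\Omega_-}\leq C(B+1).
\end{equation}
In $\Omega_+$ the function $h$ is harmonic, and $\partial_\nu h=g\cdot\nu$ on $\Gamma$ with $g:=\mu(u^0-u)$. This field is divergence free, and in $\Omega_-$ we have
\[
g=\mu\nabla\widetilde h+\mu\big(u^0-u^0(\cdot-2Ke)\big).
\]
The last term is bounded by $C\eta$, by \eqref{ADM} and Lemma~\ref{L:B}. Where $\varrho\geq2K$ it is bounded by $C\mu/\varrho$, by interior estimates. With \eqref{HL} and \eqref{TH} we get $|g|\leq C(\mu B+\eta)\varrho^{\beta-1}$. Lemma~\ref{L:H}~(iii) now gives $B\leq C(\mu B+\eta)$, so $B\leq C\eta$ for small $\eta_*$.

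Lemma~\ref{L:S} applies with $k=1$, $a_+=C\eta$, and $a_-=C$. This proves \eqref{COMP} and $\|\nabla q\|_{{\rm C}^{1/2}(\Omega_-)}\leq C$. In particular $\omega\leq C$.\medskip

\noindent{\em Step 2.} It remains to bound $\omega$ from below. By Lemma~\ref{L:B} and \eqref{TH},
\begin{equation}\label{LOW}
-\partial_yq\geq(4M^3)^{-1}-C\varrho^{\beta-1}\qquad\text{in }\Omega_-.
\end{equation}
Suppose that there is no uniform positive lower bound for small $\eta$. After translations we find states with $\eta_j\to0$, $F_j(0)=0$, $q_j(0)=0$, and $\omega_j(0)\leq1/j$. By Step~1, a subsequence converges locally in ${\rm C}^1$ up to the boundary. The limit $q$ is harmonic below a ${\rm C}^{3/2}$-graph, vanishes on the graph, and satisfies $\partial_\nu q(0)\geq0$. Integration of \eqref{LOW} gives $q\geq c\varrho-C\varrho^\beta$. So $q$ is bounded below and does not vanish identically. By Lemma~\ref{L:H}~(i) it is positive, which contradicts Hopf's lemma in ${\rm C}^{3/2}$-domains.
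\end{proof}

\section{Uniqueness of Lipschitz solutions}\label{Sec:4}

From the preceding sections we only need Lemma~\ref{L:B} here. The second step of the proof is a quantitative relative of Novikov's method for the inverse problem of potential theory, cf. \cite{Is}.

\begin{prop}\label{P:U}
Given $M\geq1$, there is $\eta>0$ such that two $(M,\eta)$-admissible solutions $(F^1,q^1)$ and $(F^2,q^2)$ on $[0,T]$ with $F^1(0)=F^2(0)$ coincide.
\end{prop}
\begin{proof}
Let $\overline F:=\max\{F^1,F^2\}$, so that $M^{-1}\leq\partial_t\overline F\leq M$. Let $\delta:=F^1-F^2$, extended by zero for $t\notin[0,T]$. We call the region between the two interfaces the \emph{gap}. Set
\[
H(t,X):=\int_0^t\nabla(q^1-q^2)(\tau,X)\,d\tau,\qquad G(t,x):=|H(t,x,\overline F(t,x))|.
\]
The field $H$ is bounded, continuous, and curl free. By \eqref{BAI},
\begin{equation}\label{DIV}
\dv H=\kappa(\chi^1-\chi^2).
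\end{equation}
In this proof $\|\cdot\|$ is the norm of $L_2((0,T)\times\R^d)$. We write $\mathcal M:=\mathcal M_t\mathcal M_x$ for the composition of the Hardy-Littlewood maximal operators in $t$ and $x$. Then $|\delta|\leq\mathcal M\delta$ almost everywhere and $\|\mathcal M\delta\|\leq C\|\delta\|<\infty$.

We first check that $\|G\|<\infty$ and that $H(t)$ is bounded in $L_2(\R^{d+1})$. Before time $t$, the point $X=(x,\overline F(t,x))$ lies above both interfaces. Hence
\[
G(t,x)^2\leq\mu^2T\int_0^T|u^1-u^2|^2(\tau,X)\,d\tau,
\]
and the substitution $y=\overline F(t,x)$ gives $\|G\|<\infty$. Next, $\nabla(q^1-q^2)+\kappa(\chi^1-\chi^2)e$ is square integrable in space and time. Let $\theta(X)$ be the length of the time interval that $X$ spends in the gap. A point that is in the gap at time $t$ entered it at most $M|\delta(t,x)|$ earlier. Therefore $\int\theta^2\,dX\leq2M\|\delta\|^2$, which gives the bound for $H$.\medskip

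\noindent{\em Step 1: The field $H$ in the gap.} Let $\Lambda\geq2M$ be fixed later, and assume $\eta\Lambda\leq1$. The constants $C$ do not depend on $\Lambda$. Fix $(t,x)$ with $\delta=\delta(t,x)>0$. Let $I$ be the vertical segment of the gap over $x$, let $X^*$ be its upper end, and put $r:=\Lambda\delta$. We claim that there is $s\geq0$ with $t-s\leq2r$, and with $s=0$ or $s\leq t-r$, such that
\begin{equation}\label{OSC}
|H(s,X)-H(s,X^*)|\leq C\Lambda^{-1}\mathcal M\delta(t,x),\qquad X\in I.
\end{equation}
If $t\leq2r$, take $s=0$. Otherwise let $s\in[t-2r,t-r]$. Then $I$ lies at least $r/(2M)$ above the graph of $\overline F(s)$. Since $H(s)$ is a bounded gradient, \eqref{DIV} gives for $X\in I$
\[
|\nabla H(s,X)|\leq C\int_{\R^d}\frac{|\delta(s,x')|}{(r+|x-x'|)^{d+1}}\,dx'\leq\frac Cr\mathcal M_x\delta(s,x).
\]
The mean of the right side over $s\in[t-2r,t-r]$ is at most $Cr^{-1}\mathcal M\delta(t,x)$. As $I$ has length $\delta$, this proves \eqref{OSC} for a suitable $s$.

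During $(s,t)$ the point $X^*$ is above both interfaces, so $|H(s,X^*)|\leq G+4\eta\Lambda\delta$. A point $X=(x,y)\in I$ is above the second interface during all of $(s,t)$. It is below the first interface exactly during a final subinterval, whose length lies between $(\overline F-y)/M$ and $M\delta$. On this subinterval we estimate $\nabla q^1$ by Lemma~\ref{L:B}. In all other cases $|\nabla q^i|\leq\eta$. For $\delta<0$ we exchange the two solutions. Altogether, in the gap,
\begin{align}
|H|&\leq G+C\mathcal M\delta,\label{G1}\\
-{\rm sign}(\delta)\,H\cdot e&\geq\frac{\overline F-y}{4M^4}-G-C\Lambda^{-1}\mathcal M\delta-8\eta\Lambda|\delta|.\label{G2}
\end{align}

\noindent{\em Step 2: $G$ controls $\delta$.} Since $H$ is curl free,
\[
2(H\cdot e)\dv H=\dv\big(2(H\cdot e)H-|H|^2e\big).
\]
The left side is integrable over $(0,T)\times\R^{d+1}$ by \eqref{DIV} and \eqref{G1}. Its integral vanishes because $H\in L_2$. Integrating \eqref{G2} over the gap therefore gives
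\[
\frac{\|\delta\|^2}{8M^4}\leq\|\delta\|\,\|G\|+(C\Lambda^{-1}+8\eta\Lambda)\|\delta\|^2.
\]
We choose first $\Lambda$ large and then $\eta$ small, and obtain
\begin{equation}\label{DG}
\|\delta\|\leq16M^4\|G\|.
\end{equation}

\noindent{\em Step 3: The energy inequality.} Let $\sigma:=1/\mu$ for $y>\overline F$ and $\sigma:=1$ for $y<\overline F$. The field $\sigma\nabla q^i+u^i$ equals $\kappa u^i$ for $F^i<y<\overline F$ and vanishes elsewhere. Hence
\[
\sigma\partial_tH=-(u^1-u^2)+g,
\]
where $g$ is supported in the gap and $|g|\leq\kappa\eta/\mu$. We multiply by $2H$ and integrate over $(0,T)\times\R^{d+1}$. The first term on the right gives zero, since gradients and divergence free fields are orthogonal in $L_2$.

On the left we integrate in time first. If the graph of $\overline F$ passes $X$ at time $t\in(0,T)$, then
\[
\int_0^T\sigma\partial_\tau|H|^2\,d\tau=\frac\kappa\mu|H(t,X)|^2+|H(T,X)|^2.
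\]
For all other $X$ the integral is nonnegative. The substitution $y=\overline F(t,x)$, together with \eqref{G1} and \eqref{DG}, leads to
\[
\frac{\kappa}{\mu M}\|G\|^2\leq\frac{2\kappa\eta}\mu\|\delta\|\big(\|G\|+C\|\delta\|\big)\leq\frac{C\kappa\eta}\mu\|G\|^2.
\]
For small $\eta$ this forces $G=0$. Then $\delta=0$ by \eqref{DG}.
\end{proof}

\section{The evolution problem}\label{Sec:5}

We now derive two a priori estimates which involve only the quantities in \eqref{ADM}. They are then combined with the subcritical local theory.

\begin{prop}\label{P:S}
Given $k\geq1$ and $M\geq1$, there are $\eta_*>0$ and $C$ with the following property. Every $(M,\eta_*)$-admissible solution on $[0,T]$ that is smooth on $(0,T]$ satisfies
\[
[\nabla^kF(t)]_{1/2}\leq Ct^{1/2-k},\qquad0<t\leq T.
\]
\end{prop}
\begin{proof}
By starting at a time $t_0>0$ and letting $t_0\to0$, we may assume smoothness on $[0,T]$. Put $A(t):=[\nabla^kF(t)]_{1/2}$. We claim that
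\begin{equation}\label{QA}
[\nabla^kq(s)]_{1/2,\Omega_+(s)}\leq C\eta_*A(s).
\end{equation}
If $A(s)=0$, the interface is flat and this is trivial. Otherwise we rescale so that $A(s)=1$. Then Lemma~\ref{L:S} applies with $a_+=C\eta_*$ and $a_-=C$, and \eqref{QA} follows because $\mu\leq\eta_*$.

By \eqref{BAI}, the function $\kappa(N(t)-N(t/2))-\int_{t/2}^tq\,ds$ is harmonic. It has less than cubic growth, so its third derivatives vanish. Let $X\in\Omega_+(t)$ and $\varrho=y-F(t,x)$. For $s<t$ we have $y-F(s,x)\geq\varrho+(t-s)/M$. From \eqref{DN}, \eqref{HL}, and \eqref{QA} we get
\[
|\nabla^{k+2}N(t,X)|\leq C(\varrho+t)^{-k}+C\eta_*\int_{t/2}^t\frac{A(s)\,ds}{(\varrho+t-s)^{3/2}}.
\]
We multiply by $\varrho^{1/2}$ and apply Theorem~\ref{T:A}. This gives
\[
A(t)\leq Ct^{1/2-k}+C\eta_*\sup_{[t/2,t]}A.
\]
The finite number $B:=\sup_{(0,T]}t^{k-1/2}A(t)$ thus satisfies $B\leq C+C\eta_*B$, and the claim follows for small $\eta_*$.
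\end{proof}

The second estimate replaces the maximum principles of the one-phase problem. Each time is compared directly with the initial time, so errors do not accumulate.

\begin{prop}\label{P:M}
Given $M'\geq1$, there are $\eta_*>0$ and $C$ with the following property. Consider an $(M',\eta_*)$-admissible solution on $[0,T]$ that is smooth on $(0,T]$. Assume that $F(0)$ belongs to an $(M,\eta)$-admissible state $(F(0),q^0)$, with $M\leq M'$ and $\eta\leq\eta_*$. Then the solution is $(M+C\eta,C\eta)$-admissible.
\end{prop}
\begin{proof}
Fix a positive time and rescale it to $1$. By Proposition~\ref{P:S} with $k=1$, Lemma~\ref{L:COMP} applies to $F^0=F(0)$ and $F=F(1)$, with $K=K(d,M')$. So \eqref{COMP} holds for $q(1)$. The same argument at each time $s\in(0,1]$ gives
\begin{equation}\label{QS}
|\nabla q(s)|\leq C\eta\quad\text{in }\Omega_+(s),\qquad[\nabla q(s)]_{1/2,\Omega_+(s)}\leq C\eta s^{-1/2}.
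\end{equation}
This is the third condition in \eqref{ADM}.

Let $w:=\int_0^1q\,ds$. Its gradient is bounded in $\R^{d+1}$. In $\Omega_+(1)$ we have $|\nabla w|\leq C\eta$ and, by \eqref{HL} and \eqref{QS},
\[
|\nabla^3w|\leq C\eta\int_0^1s^{-1/2}(\varrho+1-s)^{-3/2}\,ds\leq C\eta\varrho^{-1/2}.
\]
Hence $\|\nabla w\|_{{\rm C}^{3/2}(\Omega_+(1))}\leq C\eta$.

Let $a\in\R$ and $b\in\R^{d+1}$ satisfy $|a|+|b|\leq2M'$. Set $\ell:=a\omega+b\cdot\nu$, and assume that $\ell\geq0$ for the initial state. By \eqref{LAP} and \eqref{BAI}, the continuous function
\[
h:=a(q(1)-q^0)-b\cdot\nabla w
\]
satisfies
\begin{equation}\label{LH}
\Delta h=\kappa\big(\ell(1)\sfm(1)-\ell(0)\sfm(0)\big).
\end{equation}
Thus $h$ is superharmonic in $\Omega_-(1)$, where it grows at most like $|X|^\beta$. The set $\Omega_+(1)$ has distance at least $c$ from $\Gamma(0)$, so interior estimates apply to $q^0$ there. The bounds above therefore give
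\[
[h]_{\beta,\Omega_+(1)}+\|\nabla h\|_{{\rm C}^{1/2}(\Omega_+(1))}\leq C\eta.
\]
Let $\overline h$ be the harmonic extension of $h|_{\Gamma(1)}$ to $\Omega_-(1)$. Lemma~\ref{L:H}~(ii) and Schauder estimates give $|\nabla\overline h|\leq C\eta$. Lemma~\ref{L:H}~(i) gives $h\geq\overline h$, with equality on $\Gamma(1)$. The one-sided derivatives on $\Gamma(1)$ therefore satisfy $\partial_\nu h_-\leq\partial_\nu\overline h\leq C\eta$. By \eqref{LH},
\[
\kappa\ell(1)=\partial_\nu h_+-\partial_\nu h_-\geq-C\eta.
\]
It remains to choose $\ell=\omega-1/M$, $\ell=M-\omega$, and $\ell=M-\xi\cdot\nabla F$ with $|\xi|=1$.
\end{proof}

We next recall the local theory. Let $s_0:=d/2+5/4$, and let $\mathcal O$ be the open set of all $f\in H^{s_0}(\R^d)$ with $\omega>0$. Each $f_0\in\mathcal O$ generates a unique maximal solution
\begin{equation}\label{LOC}
f\in{\rm C}([0,T_+),\mathcal O)\cap{\rm C}^1([0,T_+),H^{s_0-1}(\R^d))\cap{\rm C}^\infty((0,T_+)\times\R^d).
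\end{equation}
This is \cite[Theorem 1.1]{MP} for $d\geq2$. For $d=1$ it is \cite[Theorem 2]{AM} with $p=2$, where $f$ is also shown to be real-analytic for $t>0$. The solution is smooth on $(0,T_+)$ in our sense. For $d=1$ this is part of \cite[Theorem 2]{AM}. For $d\geq2$ it follows by the same argument: the equation is smooth, parabolic, and translation invariant \cite{MP}, so $f(t,\cdot+\lambda t)\in H^{s_0}$ depends smoothly on $t>0$ and on small $\lambda\in\R^d$.

In both papers the one-sided traces of $u-e$ are given by singular integrals that depend continuously on $f\in H^{s_0}$, with values in $H^{s_0-1}\hookrightarrow L_\infty$. Hence the optimal constants in \eqref{ADM} are continuous in time. Testing \eqref{P'} with $u-e$ gives the energy identity
\begin{equation}\label{EN}
\frac\kappa2\frac d{dt}\|f\|_2^2+\int_{\R^{d+1}}(\mu+\kappa\chi)|u-e|^2\,dX=0.
\end{equation}

The following lemma, proved in Appendix~\ref{Sec:A}, converts uniform bounds into Sobolev bounds.

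\begin{lemma}\label{L:SOB}
Fix an integer $s\geq s_0$. There is $k=k(d,s)$ with the following property. Let $\mu\leq1/2$, and let a smooth solution on $[t_0,t_1]$ satisfy $\omega\geq1/A$ and
\[
\|f\|_2+\|\nabla f\|_{{\rm C}^k}+\|\nabla q\|_{{\rm C}^k(\Omega_+)}+\|\nabla q\|_{{\rm C}^k(\Omega_-)}\leq A.
\]
Then $\|f(t)\|_{H^{s+1}}\leq C(A,\tau)$ for $\tau>0$ and $t_0+\tau\leq t\leq t_1$.
\end{lemma}

\begin{prop}\label{P:G}
Given $M\geq1$, there are $\eta_*>0$ and $C$ with the following property. If $f_0\in H^{s_0}(\R^d)$ is $(M,\eta)$-admissible and $\eta\leq\eta_*$, then $T_+=\infty$ and the solution \eqref{LOC} is $(2M,C\eta)$-admissible. For each $t_0>0$, the norm $\|f(t)\|_{H^{s+1}}$ is bounded on $[t_0,\infty)$ in terms of $t_0$, $M$, and an upper bound for $\|f_0\|_2$.
\end{prop}
\begin{proof}
Take $k$ from Lemma~\ref{L:SOB}. Let $\eta'$ be smaller than the threshold of Proposition~\ref{P:S} for $(k+1,2M)$ and that of Proposition~\ref{P:M} for $M'=2M$. As long as the solution is $(2M,\eta')$-admissible, it is $(M+C\eta,C\eta)$-admissible by Proposition~\ref{P:M}. For small $\eta_*$ this is a strict improvement. By continuity it holds on all of $[0,T_+)$.

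Proposition~\ref{P:S}, Lemma~\ref{L:S} (applied after rescaling the time in question to $1$), and \eqref{EN} now provide the assumptions of Lemma~\ref{L:SOB} for $t\geq t_0/2$. This gives the Sobolev bound on $[t_0,T_+)$.

Suppose that $T_+<\infty$. The function $\partial_tf$ is the normal trace of $u-e$, so \eqref{EN} bounds it in $L_2(0,T_+;H^{-1/2})$. By interpolation, $f(t)$ converges in $H^{s_0}$ as $t\to T_+$. The limit belongs to $\mathcal O$ because $\omega\geq1/(2M)$. The solution can therefore be continued, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MT}]
{\em Existence:} Let $f_0$ be $(M,\eta)$-admissible. During the proof we decrease the upper bound for $\eta$ finitely many times, depending only on $d$ and $M$.

Let $f_0^\varepsilon$ be the mollification of $f_0$ at scale $\varepsilon$. After rescaling $\varepsilon$ to $1$, the interfaces $F^0=f_0$ and $F=f_0^\varepsilon+2M\varepsilon$ satisfy the assumptions of Lemma~\ref{L:COMP} with $K=K(d,M)$. Vertical translations do not affect admissibility. Hence $f_0^\varepsilon$ is $(C,C\eta)$-admissible, uniformly in $\varepsilon$. Proposition~\ref{P:G} gives global $(M',C\eta)$-admissible solutions $f^\varepsilon$, where $M'=M'(d,M)\geq M$.

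Along a subsequence, $F^\varepsilon\to F$ locally uniformly, so that $\chi^\varepsilon\to\chi$ almost everywhere. Moreover, $\nabla q^\varepsilon$ converges weakly-$*$ in $L_\infty$, and $u^\varepsilon-e$ converges weakly in $L_2$ by \eqref{EN}. The equations \eqref{P'} and the bounds \eqref{ADM} pass to the limit. We obtain a global $(M',C\eta)$-admissible solution with $f(0)=f_0$ and $f(t)\in H^{s+1}$ for $t>0$.

For almost every $t_0>0$, Proposition~\ref{P:G} applies to $f(t_0)$. By Proposition~\ref{P:U}, the resulting solution coincides with $f$ on $[t_0,\infty)$. Hence $f$ is smooth on $(0,\infty)$, belongs to ${\rm C}^\infty((0,\infty)\times\R^d)$, and is real-analytic there if $d=1$. Proposition~\ref{P:M} now shows that it is $(M+C\eta,C\eta)$-admissible. Proposition~\ref{P:S} with $k=2$ and interpolation give $\|\nabla^2f(t)\|_\infty\leq C/t$.\medskip

\noindent{\em Uniqueness and parabolic smoothing:} Claim (i) is Proposition~\ref{P:U}. For (ii), let $f$ be any $(2M,\eta_1)$-admissible solution. For almost every $t_0$, the state at time $t_0$ is $(2M,\eta_1)$-admissible. If $\eta_1$ is small, the first part of the proof, with $2M$ in place of $M$, gives a global $(3M,C\eta_1)$-admissible solution starting from this state. It coincides with $f$ on $[t_0,T]$ by Proposition~\ref{P:U}. Letting $t_0\to0$ proves (ii). We finally fix $C_0$ and decrease $\eta_0$ so that $C_0\eta_0\leq\eta_1$.\medskip

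\noindent{\em Continuous dependence:} Let $f_0^j\to f_0$ locally uniformly within an $L_2$-bounded set of $(M,\eta_0)$-admissible data. As above, each subsequence of the corresponding solutions has a further subsequence that converges to a $(2M,\eta_1)$-admissible solution with initial value $f_0$. By (i) the limit is unique. This completes the proof of (iii).
\end{proof}

\appendix
\section{Auxiliary results used in Sections \ref{Sec:3} and \ref{Sec:5}}\label{Sec:A}

This appendix contains the proofs of Lemma~\ref{L:H} and Lemma~\ref{L:SOB}.

\begin{proof}[Proof of Lemma \ref{L:H}]
For $X_0\in\Gamma$, the set $\Omega_-$ avoids the cone $X_0+[y>M|x|]$. For each small $\gamma>0$ there is a harmonic function in the complement of this cone that is homogeneous of degree $\gamma$ about $X_0$ and comparable to $|X-X_0|^\gamma$. Using it as a barrier with $\gamma=2\beta$ gives (i). With $\gamma=\beta$, Perron's method gives a harmonic extension such that $|h(X)-\phi(X_0)|\leq C[\phi]_\beta|X-X_0|^\beta$. Interior estimates and \eqref{HL} then give (ii).

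For (iii) we argue in the spirit of \cite{DK}. Put $A:=\|\varrho^{1-\beta}g\|_\infty$. By \eqref{HL}, translation, and scaling, it suffices to prove $|\nabla h(e)|\leq CA$ when $F(0)=0$. Let $\zeta$ be a radial bump function of integral one, centered at $e$ and supported in a ball of radius $c(M)$ well inside $\Omega_+$. Let $\phi$ be the finite energy solution to
\[
-\Delta\phi=\partial_i\zeta\quad\text{in }\Omega_+,\qquad\partial_\nu\phi=0\quad\text{on }\Gamma.
\]
After flattening $\Gamma$ and reflecting evenly, the De Giorgi-Nash theorem applies to the Neumann problem. It gives $\gamma=\gamma(d,M)>0$ such that
\[
\|\nabla v\|_{L_2(\Omega_+\cap B_2)}\leq CR^{-(d-1)/2-\gamma}\|\nabla v\|_{L_2(\Omega_+)}
\]
whenever $R\geq 2$ and $v$ is harmonic with zero Neumann data in $\Omega_+\cap B_R$. By duality,
\[
\|\nabla\phi\|_{L_2(\Omega_+\setminus B_R)}\leq CR^{-(d-1)/2-\gamma}.
\]
Local boundedness on dyadic annuli then gives $|\phi|\leq C(1+|X|)^{1-d-\gamma}$, after subtracting a constant.

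The Rellich field $|\nabla\phi|^2e-2\partial_y\phi\nabla\phi$ has divergence $2\partial_y\phi\,\partial_i\zeta$, and its product with $\nu$ on $\Gamma$ is $|\nabla\phi|^2$. Let $\{\theta_R\}$, $R=1,2,4,\ldots$, be a dyadic partition of unity in $\R^{d+1}$. Testing the Rellich field with a cut-off function shows that $\int_{{\rm supp}\,\theta_R}|\nabla\phi|^2\,d\sfm\leq CR^{-d-2\gamma}$. Hence $\psi_R(x):=(\theta_R\phi)(x,F(x))$ satisfies
\[
\|\nabla\psi_R\|_1+R^{-1}\|\psi_R\|_1\leq CR^{-\gamma}.
\]
Testing $\dv g=0$ with $\psi_R(x)\max\{1-\varrho/R,0\}$ gives
\[
\Big|\int_{\R^d}\psi_R\,g\cdot\nu\,dx\Big|\leq CAR^{\beta-\gamma}.
\]
We take $\beta<\gamma$. By Green's formula and the mean value property, $\partial_ih(e)$ is the sum of these integrals over $R$. Indeed, the cut-off terms at radius $R$ are $O(R^{\beta-\gamma})$ because $[h]_\beta<\infty$. Thus $|\nabla h(e)|\leq CA$.
\end{proof}

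\begin{proof}[Proof of Lemma \ref{L:SOB}]
Write $\delta_\xi f:=f(x)-f(x-\xi)$, $r:=(|\xi|^2+(\delta_\xi f)^2)^{1/2}$, and $c_d:=2/|\mathbb S^d|$. By \eqref{LAP}, the field $\nabla q+\frac{1+\mu}2e$ is the gradient of the single layer potential of $\kappa\omega\sfm$. The mean of its two normal traces gives
\[
\omega+a_\mu\mathbb K[\omega]=1,\qquad\mathbb K[\omega]:=c_d\PV\int_{\R^d}\frac{\delta_\xi f-\xi\cdot\nabla f(x)}{r^{d+1}}\,\omega(x-\xi)\,d\xi.
\]
The operator $1+a_\mu\mathbb K$ is invertible on $L_2$, with a bound that depends only on $\|\nabla f\|_\infty$. This follows from the Rellich identity, see \cite[Section 3]{MP} and the proof of \cite[Theorem 3.5]{M18}.

We split $\mathbb K$ smoothly at $|\xi|=\varepsilon$. The inner part has a kernel of size $|\xi|^{1-d}$, so by Minkowski's inequality its norm on $H^\sigma$, $0\leq\sigma\leq s$, is at most $C\varepsilon$. The outer part consists of smoothly truncated Riesz transforms multiplied by $\nabla f$, and of a kernel that is $O((1+|\xi|)^{-d-1})$ together with its derivatives. Hence
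\begin{equation}\label{KK}
\|\mathbb K[v]\|_{H^\sigma}\leq C\varepsilon\|v\|_{H^\sigma}+C_\varepsilon\|v\|_2.
\end{equation}
In particular, $(1+a_\mu\mathbb K)^{-1}$ is bounded on $H^\sigma$.

Let $g:=\partial_if$. Differentiating the equation for $\omega$ gives $(1+a_\mu\mathbb K)[\partial_tg]=-a_\mu\mathbb L[g]$, where
\[
\mathbb L[g]=c_d\,\omega(x)\PV\int_{\R^d}\frac{\delta_\xi g}{r_0^{d+1}}\,d\xi+b\cdot\nabla g+\int_{\R^d}m(x,\xi)\,\delta_\xi g\,d\xi.
\]
Here $r_0:=(|\xi|^2+(\xi\cdot\nabla f(x))^2)^{1/2}$, $b:=-\kappa^{-1}(\nabla_xq_++\nabla_xq_-)|_\Gamma$, and
\[
\frac m{c_d}:=\frac{\omega(x-\xi)}{r^{d+1}}-\frac{\omega(x)}{r_0^{d+1}}-(d+1)\frac{(\delta_\xi f-\xi\cdot\nabla f(x))\,\delta_\xi f}{r^{d+3}}\,\omega(x-\xi).
\]
The first term of $\mathbb L$ has a real symbol that is homogeneous of degree one in the frequency $\zeta$ and bounded below by $c|\zeta|$. The field $b$ is real and bounded in ${\rm C}^{k}$. For large $k$ we also have $\|m(\cdot,\xi)\|_{{\rm C}^s}\leq C|\xi|^{-d}(1+|\xi|)^{-1}$, so the last term maps $H^{s+1/2}$ to $H^s$. Thus $\mathbb L$ maps $H^{\sigma+1}$ to $H^\sigma$ for $0\leq\sigma\leq s$, and G\aa rding's inequality gives
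\[
\langle\mathbb L[g],g\rangle_{H^s}\geq c\|g\|_{H^{s+1/2}}^2-C\|g\|_{H^s}^2.
\]
The constants involve only finitely many derivatives of the coefficients, and this determines $k$. By \eqref{KK},
\[
\|\mathbb K[\partial_tg]\|_{H^{s-1/2}}\leq C\varepsilon\|g\|_{H^{s+1/2}}+C_\varepsilon\|g\|_{H^1}.
\]
Since $a_\mu\geq1/3$, a small choice of $\varepsilon$ yields
\[
\frac d{dt}\|g\|_{H^s}^2\leq-c\|g\|_{H^{s+1/2}}^2+C\|g\|_{H^s}^2.
\]
We interpolate with $\|g\|_{H^{-1}}\leq A$. Then $Y:=\|g\|_{H^s}^2$ satisfies $Y'\leq-cY^{1+1/(2s+2)}+CY$. This bounds $Y$ on $[t_0+\tau,t_1]$ independently of $Y(t_0)$.
\end{proof}

\end{document}
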